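\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{titlesec}
\newcommand{\addperiod}[1]{#1.}
\titleformat{\section}{\centering\normalfont\Large}{\thesection.}{0.5em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{0.5em}{\addperiod}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\a}{\mathbf{a}}
\renewcommand{\b}{\mathbf{b}}
\renewcommand{\k}{\mathbf{k}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}_1}
\newcommand{\indc}{\mathbf{1}}
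\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator*{\osc}{osc}

\title{Large-scale regularity for random elliptic equations\\ under first moment assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove large-scale Lipschitz and $C^{1,\gamma}$ estimates, for every $\gamma<1$, for divergence-form elliptic equations with stationary, ergodic, possibly non-symmetric coefficients. The only quantitative assumption is that the ellipticity bounds have finite first moments. It follows that an entire solution with pointwise growth of order less than two is a corrected affine function. The order two is sharp. In every dimension $d\geq3$ we construct an integrable symmetric coefficient field, bounded below by the identity, which has infinitely many linearly independent solutions of growth $O(|x|^2\log^6|x|)$.
\end{abstract}

\section{Introduction}

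\subsection{Statement of results}
This paper is about the behaviour on large scales of solutions of
\begin{equation}\label{e.PDE}
-\nabla\cdot\a\nabla u=0\quad\text{in } U\subseteq\R^d,\qquad d\geq2,
\end{equation}
when $\a$ is a stationary and ergodic random matrix field. Write $\s$ and $\k$ for the symmetric and skew-symmetric parts of $\a$, and set $\b:=\s+\k^t\s^{-1}\k$. The classical bounds on the homogenized matrix involve only the means of $\s^{-1}$ and $\b$, so the natural hypothesis is
\begin{equation}\label{e.Lambda}
\Lambda:=\E\biggl[\int_{[0,1)^d}\bigl(|\s^{-1}|+|\b|\bigr)\biggr]<\infty .
\end{equation}
Lau~\cite{Lau25} proved homogenization under~\eqref{e.Lambda} together with a coarse-grained ellipticity condition. He related the strength of that condition to the fact that the coarse-grained theory also yields large-scale regularity. We determine the order up to which large-scale regularity follows from~\eqref{e.Lambda} alone.

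Condition~\eqref{e.Lambda} is enough to construct correctors $\phi=(\phi_1,\dots,\phi_d)$. These have stationary, mean-zero gradients, and each $x_i+\phi_i$ solves~\eqref{e.PDE} in $\R^d$. The \emph{corrected affine functions} form the $(d+1)$-dimensional space
\[
\A:=\bigl\{x\mapsto c+p\cdot(x+\phi(x))\ :\ c\in\R,\ p\in\R^d\bigr\}.
\]
The precise assumptions and the notion of solution are given in Section~\ref{ss.assumptions}.

\begin{theorem}\label{t.main}
Assume stationarity~\ref{a.stat}, ergodicity~\ref{a.erg} and the first moment condition~\ref{a.mom}. There is a stationary random field $\X:\R^d\to[1,\infty)$ such that the perforated balls
\[
B_r^*:=\{x\in B_r:\X(x)<r\}
\]
have the following property. For each $\alpha\in(1,2)$ there exist $C=C(\alpha,d,\Lambda)$ and, almost surely, $\mathcal R<\infty$ such that, for all $\mathcal R\leq r\leq R$ and every solution $u$ of~\eqref{e.PDE} in $B_R$,
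\begin{equation}\label{e.C1gamma}
\inf_{\ell\in\A}\|u-\ell\|_{L^\infty(B_r^*)}\leq C\Bigl(\frac rR\Bigr)^{\alpha}\inf_{\ell\in\A}\|u-\ell\|_{L^\infty(B_R^*)} .
\end{equation}
If in addition $r\leq R/24$, then
\begin{equation}\label{e.Lip}
\frac1r\osc_{B_r^*}u+\biggl(\frac1{|B_r|}\int_{B_r^*}\nabla u\cdot\s\nabla u\biggr)^{1/2}\leq\frac CR\osc_{B_R^*}u .
\end{equation}
\end{theorem}

The perforation does not depend on $u$, and $|B_r\setminus B_r^*|=o(r^d)$ by the ergodic theorem. The sets $B_r^*$ increase to $\R^d$, so each point is covered by the estimates from its own random scale onward. Sending $R\to\infty$ gives a Liouville theorem in which $\X$ does not appear.

\begin{corollary}\label{c.Liouville}
Assume~\ref{a.stat},~\ref{a.erg} and~\ref{a.mom}. Almost surely, a solution $u$ of~\eqref{e.PDE} in $\R^d$ belongs to $\A$ if and only if there exist $\alpha<2$ and $K<\infty$ such that
\begin{equation}\label{e.growth}
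|u(x)|\leq K\bigl(1+|x|+|\phi(x)|\bigr)^{\alpha}\quad\text{for almost every }x .
\end{equation}
In particular, the solutions bounded by a multiple of $(1+|x|)^\alpha$ for some $\alpha<2$ are corrected affine functions, and they form a space of dimension at most $d+1$.
\end{corollary}

For symmetric $\a$ these results require only that $\a$ and $\a^{-1}$ be integrable. For the Laplacian with a divergence-free drift they require a locally bounded stream matrix with two moments. Above order two the picture changes completely.

\begin{theorem}\label{t.sharp}
Let $d\geq3$. There is a symmetric, locally bounded coefficient field $\a\geq\mathrm I_d$ satisfying~\ref{a.stat},~\ref{a.erg} and~\ref{a.mom} for which, almost surely, \eqref{e.PDE} has infinitely many linearly independent solutions in $\R^d$ such that
\begin{equation}\label{e.sharp}
\sup_{x\in\R^d}\frac{|u(x)|}{(1+|x|)^2\log^6(2+|x|)}<\infty
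\qquad\text{and}\qquad
\sup_{z\in\R^d}\|u\|_{L^p(z+B_1)}<\infty\quad\text{for all }p<\infty .
\end{equation}
\end{theorem}

By the first bound in~\eqref{e.sharp}, no estimate of the form~\eqref{e.C1gamma} can hold with $\alpha>2$, whatever the field $\X$ and whatever finite-dimensional space is put in place of $\A$. By the second, the Liouville theorem is false if growth is measured by $L^p$ averages with $p<\infty$, even when those averages are bounded. We leave open the endpoint $\alpha=2$, and we do not discuss higher orders in dimension two.

Large-scale regularity and the associated Liouville theorems were discovered by Avellaneda and Lin~\cite{AL87,AL89} for periodic coefficients. The theory for uniformly elliptic random coefficients is due to Armstrong and Smart~\cite{AS16} and to Gloria, Neukamm and Otto~\cite{GNO20}; see~\cite{FO16,AKM19} for higher orders. Under uniform ellipticity the solutions of any given polynomial growth form a finite-dimensional space even without stationarity~\cite{CM97}, in contrast with Theorem~\ref{t.sharp}.

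For degenerate coefficients, Bella, Fehrman and Otto~\cite{BFO18} proved a $C^{1,\gamma}$ estimate and the first-order Liouville theorem when $|\b|$ has $p$ moments and $|\s^{-1}|$ has $q$ moments, with $\frac1p+\frac1q\leq\frac2d$. Fehrman~\cite{Feh23} did so for divergence-free drifts whose stream matrix has $\max\{d,2+\delta\}$ moments. Bella and Sch\"affner~\cite{BS21} established local boundedness and the Harnack inequality in the essentially optimal range $\frac1p+\frac1q<\frac2{d-1}$. Armstrong and Kuusi~\cite{AK25} introduced coarse-grained ellipticity and proved large-scale regularity in that framework, and the corresponding De Giorgi--Nash--Moser theory is developed in~\cite{AADKM26,AAKT26}. These works use averaged norms, and~\cite{BFO18} also covers systems, so our statements do not contain theirs. In $d\geq3$ none of them reaches $p=q=1$, and Theorem~\ref{t.sharp} shows that the norms have to change at that point.

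A different approach, by entropy, is due to Benjamini, Duminil-Copin, Kozma and Yadin~\cite{BDKY15}. They showed that sublinear harmonic functions on a diffusive stationary graph are constant. Their results on functions of linear growth use volume doubling and a Poincar\'e inequality. We know of no earlier classification of the solutions of linear growth under first moments in $d\geq3$.

Our proof rests on one object: a function $V$ with
\begin{equation}\label{e.V.intro}
\nabla\cdot\a\nabla V\leq M-|\s^{-1}|,\qquad V\geq\tfrac18|x|^2,\qquad R^{-2}V(Rx)\to|x|^2\ \text{ locally in measure},
\end{equation}
where $M$ is a constant. Its sublevel sets play the role of balls. We localize a solution by subtracting a multiple of $V$ and taking the positive part. The term $-|\s^{-1}|$ then bounds the integral of $|\s^{-1}|$ on the level sets of the result, and De Giorgi's iteration closes without any higher moment. We build $V$ from a stationary obstacle problem. This uses stationarity in a way that goes beyond the convergence of averages over large balls.

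Several ingredients have a history. With zero obstacle, our obstacle problem is a version of the filling scheme of Chacon and Ornstein~\cite{CO60} and of the divisible sandpile~\cite{LMPU16}. Obstacle problems were used for the stochastic homogenization of nondivergence equations in~\cite{CSW05}. We also use Kozlov's harmonic coordinates~\cite{Koz85}, Lipschitz truncation~\cite{AF84} and the compactness method of~\cite{AL87}. The example in Theorem~\ref{t.sharp} is made of thin, highly conducting fibres, which are known to produce nonlocal effects~\cite{BB98,CS02}.

Section~\ref{s.barrier} constructs $V$, and Section~\ref{s.estimates} derives two deterministic estimates from it. Theorem~\ref{t.main} and Corollary~\ref{c.Liouville} are proved in Section~\ref{s.regularity}, and Theorem~\ref{t.sharp} in Section~\ref{s.example}. The standard construction of the correctors is recalled in Appendix~\ref{app}.

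\subsection{Statement of assumptions and notation}\label{ss.assumptions}
Let $\Omega$ be the set of measurable fields $\a=\s+\k$ with $\s$ positive definite and
\begin{equation}\label{e.Omega}
\s,\ \s^{-1}\in L^1_\loc(\R^d),\qquad \s^{-1/2}\k\s^{-1/2}\in L^\infty_\loc(\R^d).
\end{equation}
The last condition is the first of the two alternatives allowed in~\cite{Lau25}. It is qualitative and enters none of our constants. Let $T_z\a:=\a(\cdot+z)$. We assume that the law $\P$ of $\a$ on $\Omega$ has the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item\label{a.stat} \emph{Stationarity:} $\P$ is invariant under $T_z$ for every $z\in\Z^d$.
\item\label{a.erg} \emph{Ergodicity:} an event invariant under all $T_z$, $z\in\Z^d$, has probability $0$ or $1$.
\item\label{a.mom} \emph{First moments:} the constant $\Lambda$ in~\eqref{e.Lambda} is finite.
\end{enumerate}

A random field $f$ is \emph{stationary} if $f(x+z,\a)=f(x,T_z\a)$ for $z\in\Z^d$, and then $\langle f\rangle:=\E\int_{[0,1)^d}f$. We use the ergodic theorem in the following form~\cite[Chapter 7]{JKO94}: if $\langle|f|\rangle<\infty$, then almost surely
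\begin{equation}\label{e.ergodic}
f(R\,\cdot)\rightharpoonup\langle f\rangle\quad\text{weakly in }L^1_\loc(\R^d)\text{ as }R\to\infty .
\end{equation}

We write $|\xi|_\s^2:=\xi\cdot\s\xi$, and similarly for $\b$. Since $\a^t\s^{-1}\a=\a\s^{-1}\a^t=\b$,
\begin{equation}\label{e.CS}
|\xi|\leq|\s^{-1}|^{1/2}|\xi|_\s\qquad\text{and}\qquad|\xi\cdot\a\xi'|\leq\min\bigl\{|\xi|_\s|\xi'|_\b,\ |\xi|_\b|\xi'|_\s\bigr\}.
\end{equation}
The space $H^1_{\s,\loc}(U)$ consists of the $u\in W^{1,1}_\loc(U)$ with $|\nabla u|_\s\in L^2_\loc(U)$; we omit $U$ when $U=\R^d$. It contains the Lipschitz functions. It is stable under truncation, under composition with $C^1$ maps of bounded gradient, and under products of bounded elements. A \emph{solution} in $U$ is a function $u\in H^1_{\s,\loc}(U)$ with $\int\nabla\varphi\cdot\a\nabla u=0$ for every compactly supported $\varphi\in H^1_{\s,\loc}(U)$.

For a ball $U$, let $H^1_{\s,0}(U)$ be the set of elements of $H^1_{\s,\loc}$ which vanish outside $U$. It is a Hilbert space with norm $(\int|\nabla u|_\s^2)^{1/2}$. By~\eqref{e.Omega}, the form $\int\nabla\varphi\cdot\a\nabla u$ is bounded and coercive on it. Suprema and oscillations are essential ones, and repeated indices are summed.

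\section{Construction of the barrier}\label{s.barrier}

\subsection{Harmonic coordinates}
The facts we need about correctors are collected in the next proposition, which is proved in Appendix~\ref{app}.

\begin{proposition}\label{p.correctors}
There is a random map $\Phi=x+\phi:\R^d\to\R^d$ whose components are almost surely solutions in $\R^d$, such that $\nabla\Phi_i$ is stationary, $\langle\nabla\Phi_i\rangle=e_i$ and $\langle|\nabla\Phi_i|_\s^2\rangle\leq\Lambda$. Almost surely, $R^{-1}\Phi(Rx)\to x$ in $L^1_\loc(\R^d)$ as $R\to\infty$.
\end{proposition}

Fix such a map $\Phi$, and a map $\Phi^*$ with the same properties for $\a^t$. Define
\begin{equation}\label{e.A}
A_{ij}:=\nabla\Phi_i^*\cdot\s\nabla\Phi_j^*\qquad\text{and}\qquad\bar A:=\langle A\rangle .
\end{equation}
By~\eqref{e.CS} we have $|p|\leq\langle|\nabla(p\cdot\Phi^*)|\rangle\leq\Lambda^{1/2}(p\cdot\bar Ap)^{1/2}$. Hence $\Lambda^{-1}\mathrm I_d\leq\bar A\leq d\Lambda\,\mathrm I_d$.

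We have no pointwise bound on $\phi$. The following decomposition moves its large values into a stationary field.

\begin{lemma}\label{l.decompose}
There is a stationary field $\chi$ with components in $H^1_{\s,\loc}$ such that, almost surely, $\Psi:=\Phi-\chi$ has the property that $x\mapsto\Psi(x)-x$ is $\frac12$-Lipschitz.
\end{lemma}

\begin{proof}
Fix $i$ and let $\epsilon:=1/(2\sqrt d)$. Let $v(x)$ be the average of $\phi_i$ over $x+B_L$. Then $v$ is continuous, $\phi_i-v$ and $\nabla v$ are stationary, and $\langle|\nabla v|\rangle\to0$ as $L\to\infty$ by the mean ergodic theorem. Let $m(x)$ be the supremum of the averages of $|\nabla v|$ over balls centred at $x$. Wiener's maximal inequality and the usual pointwise Sobolev inequality give
\[
\langle\indc_{\{m>t\}}\rangle\leq Ct^{-1}\langle|\nabla v|\rangle\qquad\text{and}\qquad|v(x)-v(y)|\leq C|x-y|\bigl(m(x)+m(y)\bigr).
\]
For large $L$ the stationary set $\mathcal G:=\{m\leq\epsilon/2C\}$ is therefore almost surely nonempty, and $v$ is $\epsilon$-Lipschitz on it. The function $\tilde v(x):=\inf_{y\in\mathcal G}(v(y)+\epsilon|x-y|)$ is finite and $\epsilon$-Lipschitz on $\R^d$. Its definition commutes with translations and with adding constants to $\phi_i$. Hence $\chi_i:=\phi_i-\tilde v$ is stationary.
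\end{proof}

No integrability of $\chi$ is claimed. We choose the additive constant in $\Phi$ so that $\Psi(0)=0$. Then
\begin{equation}\label{e.Psi}
\tfrac12|x|\leq|\Psi(x)|\leq\tfrac32|x|\qquad\text{and}\qquad|\nabla\Psi_i|\leq\tfrac32 .
\end{equation}

\subsection{A stationary obstacle problem}
Set
\[
f:=|\s^{-1}|+2\sum_{i=1}^d|\nabla\Phi_i|_\s^2,\qquad\text{so that}\qquad\langle f\rangle\leq(1+2d)\Lambda .
\]
We look for a finite stationary function $H\geq1+|\chi|^2$ with $\nabla\cdot\a\nabla H\leq M-f$. It need not be locally bounded, so the inequality is formulated through truncations.

\begin{proposition}\label{p.H}
There exist a constant $M=C(d)\Lambda$ and a stationary field $H$ such that the following holds almost surely. We have $1+|\chi|^2\leq H<\infty$ almost everywhere. For each $T<\infty$ we have $H\wedge T\in H^1_{\s,\loc}$, and
\begin{equation}\label{e.H}
\int\nabla\varphi\cdot\a\nabla(H\wedge T)\geq\int(f-M)\varphi
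\end{equation}
for every bounded, compactly supported, nonnegative $\varphi\in H^1_{\s,\loc}$ which vanishes on $\{H\geq T\}$.
\end{proposition}

\begin{proof}
\emph{Step 1: Approximation.} For $m\in\mathbb N$ and $y\in\R^d$, let
\[
F_m(y):=1+\frac{|y|^2}{1+|y|^2/m}.
\]
Both $F_m$ and $DF_m$ are bounded. Moreover $|DF_m|^2\leq4F_m$, $|D^2F_m|\leq10$, and $F_m(y)\uparrow1+|y|^2$. Put $\psi_m:=F_m(\chi)$ and $f_m:=f\wedge m$.

Let $U$ be a ball. By Stampacchia's theorem~\cite[Chapter II]{KS80} there is a unique function $H_{U,m}=\psi_m+w$, with $0\leq w\in H^1_{\s,0}(U)$, such that
\[
\int\nabla(v-w)\cdot\a\nabla H_{U,m}\geq\int(f_m-M)(v-w)\qquad\text{for all }0\leq v\in H^1_{\s,0}(U).
\]
Taking $v=w\pm t\varphi$, we see that every nonnegative $\varphi\in H^1_{\s,0}(U)$ satisfies
\begin{equation}\label{e.VI}
\int\nabla\varphi\cdot\a\nabla H_{U,m}\geq\int(f_m-M)\varphi,\qquad\text{with equality if }\varphi\leq2w .
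\end{equation}

The function $H_{U,m}$ increases with $U$ and with $m$. Indeed, let $U\subseteq U'$ and $m\leq m'$, and put $\varphi:=(H_{U,m}-H_{U',m'})_+$. Then $\varphi\leq w$, and subtracting the two instances of~\eqref{e.VI} gives $\int|\nabla\varphi|_\s^2\leq0$. It follows that
\[
H_m:=\lim_{U\uparrow\R^d}H_{U,m}\qquad\text{and}\qquad H:=\lim_{m\to\infty}H_m
\]
exist in $[1,\infty]$ and do not depend on the exhausting sequence of balls. They are therefore stationary, and $H\geq1+|\chi|^2$.

\smallskip
\emph{Step 2: Comparison with the obstacle.} Let $\sigma=\sigma_{U,m}:=\psi_m/H_{U,m}\in(0,1]$. We claim that
\begin{equation}\label{e.key}
M\int_U(1-\sigma^2)\leq C(d)\int_U\bigl(f+|\b|\bigr).
\end{equation}
The function $1-\sigma^2$ belongs to $H^1_{\s,0}(U)$, and $0\leq1-\sigma^2\leq2w/H_{U,m}\leq2w$. We use it in the equality case of~\eqref{e.VI}. Since $\sigma\nabla H_{U,m}=\nabla\psi_m-H_{U,m}\nabla\sigma$, this gives
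\begin{equation}\label{e.key1}
M\int_U(1-\sigma^2)\leq\int_Uf+2\int_U\nabla\sigma\cdot\a\nabla\psi_m-2\int_UH_{U,m}|\nabla\sigma|_\s^2 .
\end{equation}
In the middle term we write $\nabla\psi_m=\partial_iF_m(\chi)(\nabla\Phi_i-\nabla\Psi_i)$. By~\eqref{e.CS}, \eqref{e.Psi} and the bound $|DF_m(\chi)|^2\leq4H_{U,m}$,
\begin{equation}\label{e.key2}
\bigl|\partial_iF_m(\chi)\,\nabla\sigma\cdot\a\nabla\Psi_i\bigr|\leq H_{U,m}|\nabla\sigma|_\s^2+C|\b| .
\end{equation}
For the remaining part we test the equation of $\Phi_i$ with $(1-\sigma)\partial_iF_m(\chi)$ and obtain
\[
\int_U\partial_iF_m(\chi)\,\nabla\sigma\cdot\a\nabla\Phi_i=\int_U(1-\sigma)\,\partial_{ij}F_m(\chi)\,(\nabla\Phi_j-\nabla\Psi_j)\cdot\a\nabla\Phi_i .
\]
The Hessian is symmetric, so $\k$ drops out of $\partial_{ij}F_m\,\nabla\Phi_j\cdot\a\nabla\Phi_i$. Also $|\nabla\Psi_j\cdot\a\nabla\Phi_i|\leq C|\b|^{1/2}|\nabla\Phi_i|_\s$. The last display is thus at most $C\int_U(f+|\b|)$. Together with~\eqref{e.key1} and~\eqref{e.key2}, this proves~\eqref{e.key}.

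\smallskip
\emph{Step 3: Finiteness on a set of positive density.} Choose $M=C(d)\Lambda$ so large that the stationary integrand on the right of~\eqref{e.key}, including its constant, has mean at most $M/2$. Fix $L>\sqrt d$. If $z\in\Z^d$ and $z+B_L\subseteq B_N$, then $\sigma_{B_N,m}\leq\sigma_{z+B_L,m}$. Integrate over $z+[0,1)^d$, take expectations and sum over these $z$. Dividing by $|B_N|$ and sending $N\to\infty$, we get from~\eqref{e.key}
\[
\E\int_{[0,1)^d}\bigl(1-\sigma_{B_L,m}^2\bigr)\leq\tfrac12 .
\]
Now let $L\to\infty$ and then $m\to\infty$. By bounded convergence,
\[
\bigl\langle(1+|\chi|^2)^2/H^2\bigr\rangle\geq\tfrac12 .
\]
By ergodicity, $\{H<\infty\}$ almost surely has positive measure.

\smallskip
\emph{Step 4: Passage to the limit.} Let $h_n:=H_{B_n,n}$, so that $1\leq h_n\uparrow H$. Given $\zeta\in C_c^\infty(\R^d)$ and $n$ large, take $\varphi=\zeta^2/h_n$ in~\eqref{e.VI}. By~\eqref{e.CS} and Young's inequality,
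\begin{equation}\label{e.log}
\int\zeta^2|\nabla\log h_n|_\s^2\leq2M\int\zeta^2+4\int|\b||\nabla\zeta|^2 .
\end{equation}
Thus $\nabla\log h_n$ is bounded in $L^1$ on every ball. By Step~3, the functions $\log h_n$ are uniformly bounded on some fixed set of positive measure. The Poincar\'e inequality shows that they are bounded in $L^1_\loc$. Hence $H<\infty$ almost everywhere.

By~\eqref{e.log} again, $H\wedge T\in H^1_{\s,\loc}$, and $\s^{1/2}\nabla(h_n\wedge T)$ converges to $\s^{1/2}\nabla(H\wedge T)$ weakly in $L^2_\loc$. Let $\varphi$ be as in the statement. Its gradient vanishes almost everywhere on $\{h_n\geq T\}\subseteq\{H\geq T\}$. We may therefore replace $h_n$ by $h_n\wedge T$ in~\eqref{e.VI}. Sending $n\to\infty$ gives~\eqref{e.H}.
\end{proof}

We can now define the barrier, its sublevel sets, and the field in Theorem~\ref{t.main}:
\[
V:=|\Phi|^2+H,\qquad D_R:=\{V<R^2\},\qquad\X:=H^{1/2}.
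\]
From $\Phi=\Psi+\chi$, $|\chi|^2\leq H$ and~\eqref{e.Psi}, we get $\frac18|x|^2\leq V\leq\frac92|x|^2+3H$. Consequently, up to null sets,
\begin{equation}\label{e.inclusions}
B^*_{R/3}\subseteq D_R\subseteq B^*_{3R},\qquad\text{and}\qquad|\Phi|\leq R\ \text{ on }D_R .
\end{equation}
Applying~\eqref{e.ergodic} to the fields $\indc_{\{H>T\}}$ shows that $R^{-2}H(Rx)\to0$ locally in measure. So, almost surely,
\begin{equation}\label{e.V.limit}
R^{-2}V(Rx)\to|x|^2\quad\text{locally in measure as }R\to\infty .
\end{equation}

The function $V\wedge R^2$ belongs to $H^1_{\s,\loc}$, and we write $\nabla V$ for its gradient on $D_R$. Let $\varphi\in H^1_{\s,\loc}$ be bounded and nonnegative, and suppose that it vanishes outside $D_R$. Since $\Phi$ is bounded on $D_R$, we may test the equation of $\Phi_i$ with $\varphi\Phi_i$. This gives $\int\nabla\varphi\cdot\a\nabla|\Phi|^2=-2\sum_i\int\varphi|\nabla\Phi_i|_\s^2$. Adding~\eqref{e.H}, we obtain the weak form of the inequality in~\eqref{e.V.intro}:
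\begin{equation}\label{e.V}
\int\nabla\varphi\cdot\a\nabla V\geq\int\bigl(|\s^{-1}|-M\bigr)\varphi .
\end{equation}

\section{Estimates in perforated balls}\label{s.estimates}

Fix a realization for which~\eqref{e.inclusions} and~\eqref{e.V} hold. Let $u$ be a solution in $B_{4R}$ with $|u|\leq K$ on $D_R$. Let $\lambda>0$ and $c\in\R$ satisfy $K+c\leq\lambda R^2$, and define
\begin{equation}\label{e.z}
z:=(u+c-\lambda V)_+\indc_{D_R}.
\end{equation}
If $u_K$ is the truncation of $u$ at $\pm K$, then $z=(u_K+c-\lambda(V\wedge R^2))_+$ in $B_{4R}$. So $z$ is a bounded element of $H^1_{\s,0}(B_{3R})$, and $\nabla z=\nabla u-\lambda\nabla V$ on $\{z>0\}$. It follows from~\eqref{e.V} that
\begin{equation}\label{e.z.sub}
\int\nabla\varphi\cdot\a\nabla z+\lambda\int|\s^{-1}|\varphi\leq\lambda M\int\varphi
\end{equation}
for every bounded, nonnegative $\varphi\in H^1_{\s,\loc}$ which vanishes on $\{z=0\}$.

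\subsection{Energy estimate}
The first lemma takes the place of the Caccioppoli inequality.

\begin{lemma}\label{l.energy}
The function $z$ in~\eqref{e.z} satisfies
\begin{equation}\label{e.energy}
\int|\nabla z|_\s^2\leq\lambda M\int z .
\end{equation}
Moreover, with $A$ as in~\eqref{e.A}, every nonnegative $\eta\in C_c^\infty(\R^d)$ satisfies
\begin{equation}\label{e.weak}
-\int z\,A_{ij}\,\partial_{ij}\eta(\Phi^*/R)\leq\lambda R^2M\int_{B_{3R}}\eta(\Phi^*/R).
\end{equation}
\end{lemma}

\begin{proof}
For~\eqref{e.energy}, take $\varphi=z$ in~\eqref{e.z.sub}. Next let $\tilde\eta:=\eta(\Phi^*/R)$ and take $\varphi=\tilde\eta\min\{z/\delta,1\}$. The term in which the gradient falls on the second factor is nonnegative. Dropping it and sending $\delta\to0$ gives
\[
\int\nabla\tilde\eta\cdot\a\nabla z\leq\lambda M\int_{B_{3R}}\tilde\eta .
\]
Testing the equation $\nabla\cdot\a^t\nabla\Phi_i^*=0$ with $z\,\partial_i\eta(\Phi^*/R)$, we find
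\[
\int\nabla\tilde\eta\cdot\a\nabla z=\frac1R\int\partial_i\eta(\Phi^*/R)\,\nabla z\cdot\a^t\nabla\Phi_i^*=-\frac1{R^2}\int z\,\partial_{ij}\eta(\Phi^*/R)\,\nabla\Phi_j^*\cdot\a^t\nabla\Phi_i^* .
\]
By the symmetry of the Hessian, $\a^t$ may be replaced by $\s$ in the last integral.
\end{proof}

We will apply the lemma with $K=1$ to the two functions
\begin{equation}\label{e.zpm}
z^\pm:=\bigl(\pm u+2-3R^{-2}V\bigr)_+\indc_{D_R}.
\end{equation}
They take values in $[0,3]$. Both are positive on $D_{R/2}$, so $u=\frac12(z^+-z^-)$ there. By~\eqref{e.energy} and homogeneity, every solution in $B_{4R}$ satisfies
\begin{equation}\label{e.Caccioppoli}
\int_{D_{R/2}}|\nabla u|_\s^2\leq C(d)MR^{d-2}\Bigl(\osc_{D_R}u\Bigr)^2 .
\end{equation}

\subsection{A maximum principle on small sets}
The second lemma turns smallness in measure into uniform smallness.

\begin{lemma}\label{l.max}
The function $z$ in~\eqref{e.z} satisfies $\sup z\leq C(d)\,\lambda M^2\,|\{z>0\}|^{2/d}$.
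\end{lemma}

\begin{proof}
Let $\mu(t):=|\{z>t\}|$, and fix $t\geq0$ and $\delta>0$. Take $\varphi=(z-t)_+\wedge\delta$ in~\eqref{e.z.sub}. The first integral equals $\int|\nabla\varphi|_\s^2\geq0$, and the second gives
\[
\int_{\{z>t+\delta\}}|\s^{-1}|\leq M\mu(t).
\]
Now take instead $\varphi=(z-t-\delta)_+\wedge\delta$. This time we keep the first integral and get $\int|\nabla\varphi|_\s^2\leq\lambda M\delta\mu(t)$. By the Sobolev inequality in $W^{1,1}(\R^d)$ and~\eqref{e.CS},
\[
\delta\,\mu(t+2\delta)^{1-1/d}\leq C\int|\nabla\varphi|\leq C\biggl(\int_{\{z>t+\delta\}}|\s^{-1}|\biggr)^{1/2}\biggl(\int|\nabla\varphi|_\s^2\biggr)^{1/2}\leq CM(\lambda\delta)^{1/2}\mu(t).
\]
If $\mu(t)>0$, the choice $\delta=4C^2\lambda M^2\mu(t)^{2/d}$ yields $\mu(t+2\delta)\leq\frac12\mu(t)$. Iterate, starting from $t=0$. The increments decrease geometrically, and their sum is at most $C(d)\lambda M^2\mu(0)^{2/d}$.
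\end{proof}

\section{Large-scale regularity}\label{s.regularity}

We work on the event of full probability on which the conclusions of Section~\ref{s.barrier} hold, and on which~\eqref{e.ergodic} holds for $|\s^{-1}|$ and for the entries of $A$.

\begin{proposition}\label{p.onestep}
For each $\beta\in(1,2)$ there is $C_1=C_1(\beta,d,\Lambda)$ with the following property. For every $\theta\in(0,\frac12)$ there is a random $R_0<\infty$ such that, if $R\geq R_0$ and $u$ is a solution in $B_{4R}$, then
\[
\inf_{\ell\in\A}\|u-\ell\|_{L^\infty(D_{\theta R})}\leq C_1\theta^\beta\|u\|_{L^\infty(D_R)} .
\]
\end{proposition}

\begin{proof}
Let $R_n\to\infty$, and let $u_n$ be solutions in $B_{4R_n}$ with $|u_n|\leq1$ on $D_{R_n}$. It suffices to show that the infimum is at most $C_1\theta^\beta$ along a subsequence.

\smallskip
\emph{Step 1: Compactness.} Define $z_n^\pm$ by~\eqref{e.zpm}. By~\eqref{e.CS}, \eqref{e.energy} and~\eqref{e.ergodic}, for large $n$,
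\[
\int|\nabla z_n^\pm|\leq\biggl(\int_{B_{3R_n}}|\s^{-1}|\biggr)^{1/2}\bigl(CMR_n^{d-2}\bigr)^{1/2}\leq CR_n^{d-1}.
\]
The rescaled functions $z_n^\pm(R_n\,\cdot)$ are thus bounded in $W^{1,1}_0(B_3)$. Along a subsequence they converge in $L^1$ to functions $\bar z^\pm$. By~\eqref{e.V.limit}, the symmetric difference of $R_n^{-1}D_{R_n/2}$ and $B_{1/2}$ has measure tending to zero. Hence $u_n(R_n\,\cdot)$ converges in measure on $B_{1/2}$ to a function $\bar u$ with $|\bar u|\leq1$, and
\[
\bar z^\pm=\pm\bar u+2-3|x|^2\quad\text{in }B_{1/2}.
\]

\smallskip
\emph{Step 2: Regularity of the limit.} Rescale~\eqref{e.weak}, with $\lambda=3R_n^{-2}$. The coefficients $A_{ij}(R_n\,\cdot)$ converge weakly in $L^1(B_3)$, and so they are equi-integrable. The other factors are uniformly bounded and converge in measure. We may therefore pass to the limit, and we obtain $-\bar A_{ij}\partial_{ij}\bar z^\pm\leq3M$ in the sense of distributions. The two signs together give
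\[
|\bar A_{ij}\partial_{ij}\bar u|\leq3M\quad\text{in }B_{1/2}.
\]
By the interior $C^{1,\beta-1}$ estimate for Poisson's equation with bounded right-hand side, there are $c\in\R$ and $p\in\R^d$ such that
\begin{equation}\label{e.Taylor}
4(1+|c|+|p|)\leq C_0\qquad\text{and}\qquad|\bar u(x)-c-p\cdot x|\leq C_0|x|^\beta\quad\text{in }B_{1/2},
\end{equation}
where $C_0=C_0(\beta,d,\Lambda)$.

\smallskip
\emph{Step 3: The uniform bound.} Let $\ell_n:=c+p\cdot\Phi/R_n\in\A$. Then $|u_n-\ell_n|\leq C_0/4$ on $D_{R_n}$. The function
\[
y_n:=\bigl(u_n-\ell_n-2C_0\theta^\beta-C_0\theta^{\beta-2}R_n^{-2}V\bigr)_+\indc_{D_{R_n}}
\]
has the form~\eqref{e.z} with $\lambda=C_0\theta^{\beta-2}R_n^{-2}$, and it vanishes outside $D_{R_n/2}$. After rescaling, the expression in parentheses converges in measure on $B_{1/2}$. By~\eqref{e.Taylor} and the inequality $|x|^\beta\leq\theta^\beta+\theta^{\beta-2}|x|^2$, its limit is at most $-C_0\theta^\beta$. Therefore $|\{y_n>0\}|=o(R_n^d)$, and Lemma~\ref{l.max} gives $\sup y_n\to0$.

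On $D_{\theta R_n}$ this reads $u_n-\ell_n\leq3C_0\theta^\beta+o(1)$. The same argument applies to $\ell_n-u_n$, so we may take $C_1:=4C_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Choose $\beta\in(\alpha,2)$, and then $\theta$ with $C_1\theta^\beta\leq\theta^\alpha$. Let $R_0$ be given by Proposition~\ref{p.onestep}. By Proposition~\ref{p.correctors}, \eqref{e.inclusions} and~\eqref{e.V.limit}, there is $\mathcal R\geq R_0$ such that
\begin{equation}\label{e.norms}
\rho|p|\leq\osc_{D_\rho}\,p\cdot\Phi\leq2\rho|p|\qquad\text{for all }\rho\geq\mathcal R\text{ and }p\in\R^d .
\end{equation}

Let $u$ be a solution in $B_R$. We may assume that it is bounded on $B_R^*$. Put $\mathcal E(\rho):=\inf_{\ell\in\A}\|u-\ell\|_{L^\infty(D_\rho)}$. Proposition~\ref{p.onestep}, applied to $u-\ell$ for each $\ell\in\A$, gives $\mathcal E(\theta\rho)\leq\theta^\alpha\mathcal E(\rho)$ for $\mathcal R\leq\rho\leq R/4$. Since $\mathcal E$ is nondecreasing, iteration yields
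\begin{equation}\label{e.decay}
\mathcal E(\rho)\leq C(\rho/R)^\alpha\,\mathcal E(R/4)\qquad\text{for }\mathcal R\leq\rho\leq R/4 .
\end{equation}
By~\eqref{e.inclusions}, $B_r^*\subseteq D_{3r}$ and $D_{R/4}\subseteq B_R^*$. So~\eqref{e.decay} proves~\eqref{e.C1gamma} for $r\leq R/12$. For larger $r$ it is trivial.

For~\eqref{e.Lip}, normalize so that $\osc_{B_R^*}u=1$, and let $\rho_j:=2^{-j}R/4$. As long as $\rho_j\geq\mathcal R$, we can use~\eqref{e.decay} to choose $\ell_j=c_j+p_j\cdot\Phi$, with $p_0=0$, such that $|u-\ell_j|\leq C2^{-j\alpha}$ on $D_{\rho_j}$. By~\eqref{e.norms},
\[
|p_{j+1}-p_j|\leq C2^{-j(\alpha-1)}R^{-1},
\]
and hence $|p_j|\leq C/R$. It follows that $\osc_{D_\rho}u\leq C\rho/R$ for $\mathcal R\leq\rho\leq R/4$. Taking $\rho=6r$ and applying~\eqref{e.Caccioppoli} at this radius gives~\eqref{e.Lip}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.Liouville}]
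Elements of $\A$ satisfy~\eqref{e.growth} with $\alpha=1$. Conversely, let $u$ be an entire solution satisfying~\eqref{e.growth}, where we may assume $\alpha\geq1$. By~\eqref{e.inclusions}, $\mathcal E(R)=O(R^\alpha)$. Apply~\eqref{e.decay} with an exponent in $(\alpha,2)$ and send $R\to\infty$. This gives $\mathcal E(\rho)=0$ for all $\rho\geq\mathcal R$. So $u$ agrees on each $D_\rho$ with an element of $\A$, which by~\eqref{e.norms} does not depend on $\rho$. Since $V$ is finite almost everywhere, $u\in\A$.
\end{proof}

\section{Failure of the Liouville theorem above order two}\label{s.example}

It is enough to prove Theorem~\ref{t.sharp} for $d=3$. For $d>3$ one extends $\a$ by the identity in the extra directions and lets nothing depend on the extra variables.

We place an infinite binary tree of thin wires in each slab $\{j<x_3<j+1\}$. A current can enter such a tree from its end at infinity and leave through the leaves. A wire of length $L$ then carries a current of order $L^2$. This is compatible with $\langle|\a|\rangle<\infty$ as soon as the potential on the wire is slightly larger than $L^2$. We first build a supersolution describing this situation, and then extract solutions from it.

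\subsection{The coefficient field}
We work in the slab $\{0\leq x_3\leq1\}$ and write $x=(x',x_3)$.

\smallskip
\emph{Step 1: The tree.} Let $\omega$ be a pair of independent $2$-adic integers with Haar distribution. The group $\Z^2$ acts on $\omega$ by translation. This action is ergodic, because $\Z^2$ is a dense subgroup. For $n\geq0$, let $\mathcal Q_n$ be the tiling of $\R^2$ by rectangles of size $2^{\lceil n/2\rceil}\times2^{\lfloor n/2\rfloor}$ whose corners are congruent to $\omega$ modulo the side lengths. Each $Q\in\mathcal Q_n$ is one half of a rectangle $Q'\in\mathcal Q_{n+1}$. Below, $n$ always denotes the level of $Q$.

Join the centre of $Q$ to the centre of $Q'$ by a segment, and let $\tau_Q$ be its unit direction. Then $\tau_Q\perp\tau_{Q'}$. These segments form the familiar H-tree. Apart from its last point, the segment of $Q$ lies in the interior of $Q$ and, if $n\geq1$, on the line which divides $Q$ into its two halves. So two segments can meet only at a common endpoint. All of them lie in the half-integer grid, so disjoint segments are at distance at least $\frac12$.

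Move the centre of $Q$ by $\tau_Q/10$ and place it in the plane $\{x_3=\frac12\}$. Call this point $v_Q$. The edges $e_Q:=[v_Q,v_{Q'}]$ again form an embedded tree $\mathcal T$, and a unit ball meets a bounded number of them. The length of $e_Q$ is at most $2^{n/2}$. Its unit direction $t_Q$ satisfies
\begin{equation}\label{e.angles}
t_Q\cdot\tau_Q>0\qquad\text{and}\qquad t_Q\cdot\tau_{Q'}>0 .
\end{equation}
Every choice made below near $e_Q$ depends only on $n$, once it is expressed in the frame $(v_Q;\tau_Q,\tau_{Q'})$. The resulting fields are therefore stationary under $\Z^2$.

\smallskip
\emph{Step 2: A potential near the tree.} Let $h_n:=5(n+1)^22^n$ and $m_n:=(n+1)^22^{n/2}$. We define a smooth function $\hat h$ on a planar neighbourhood of $\mathcal T$ such that
\[
\hat h(v_Q)=h_n\qquad\text{and}\qquad t_Q\cdot\nabla\hat h>2m_n\ \text{ on }e_Q .
\]
Very close to $v_Q$, let $\hat h$ be affine, with gradient a large multiple of $\tau_Q$. By~\eqref{e.angles}, the slope condition then holds on all the edges at $v_Q$. The mean slope along $e_Q$ has to be at least $(h_{n+1}-h_n)2^{-n/2}\geq5m_n$. So we can interpolate along $e_Q$ with slope greater than $2m_n$. We interpolate the normal derivative arbitrarily, and extend affinely in the normal direction.

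Put $h(x):=\hat h(x')-\frac12(2+\Delta\hat h(x'))(x_3-\frac12)^2$, so that $\Delta h=-2$ on the plane $\{x_3=\frac12\}$. For small enough radii $r_n\leq\frac18$, the function $h$ is smooth on $\mathcal N:=\bigcup_Q(e_Q+B_{r_n})$, and
\begin{equation}\label{e.h}
\Delta h\leq-1\quad\text{and}\quad4\leq h\leq2h_{n+1}\qquad\text{on }e_Q+B_{r_n}.
\end{equation}

\smallskip
\emph{Step 3: A superharmonic extension.} Fix a smooth concave function $q$ on $[0,1]$ with $q(t)=3t$ on $[0,\frac14]$, $q(t)=1+t$ on $[\frac34,1]$, and $q''\leq-1$ on $[\frac38,\frac58]$. Fix a radial function $\Gamma\geq0$ which is supported in $B_{1/8}$, smooth away from the origin, and equal to $1/|x|$ near the origin. Then $\Delta\Gamma\leq C\indc_{B_{1/8}}$. Define
\[
S(x):=q(x_3)+\sum_Q\epsilon_n\int_{e_Q}\Gamma(x-y)\,d\mathcal H^1(y).
\]
If the $\epsilon_n\in(0,1)$ are small enough, then $S$ is superharmonic and $S\leq3$ outside $\bigcup_Q(e_Q+B_{r_n/2})$. The function $S$ tends to $+\infty$ at $\mathcal T$, at most logarithmically. In particular its $L^p$ norms on unit balls are uniformly bounded, for each $p<\infty$.

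Let $W:=\min\{S,h\}$ on $\mathcal N$ and $W:=S$ elsewhere. Since $S<h$ near $\partial\mathcal N$, the function $W$ is locally Lipschitz and superharmonic. It equals $q(x_3)$ when $|x_3-\frac12|\geq\frac18$. There are radii $r_n'>0$ such that $W=h$ on $e_Q+B_{r_n'}$.

\smallskip
\emph{Step 4: The wires.} Let $\delta_n>0$ be small. For $y\in B_1$, let $\gamma_{Q,y}$ be the oriented segment from $v_Q+\delta_ny$ to $v_{Q'}+\delta_{n+1}y$. Define a bounded vector field $J_Q$ by
\[
\int J_Q\cdot\mathbf g=\frac1{|B_1|}\int_{B_1}\biggl(\int_{\gamma_{Q,y}}\mathbf g\cdot d\mathbf l\biggr)dy\qquad\text{for all continuous vector fields }\mathbf g .
\]
Then $\nabla\cdot J_Q=\rho_Q-\rho_{Q'}$, where $\rho_Q$ is the uniform probability density on $v_Q+B_{\delta_n}$. We choose the $\delta_n$ so small that
\[
\operatorname{supp}J_Q\subseteq e_Q+B_{r_n'},\qquad J_Q\cdot\nabla h\geq m_n|J_Q|,\qquad\int|J_Q|\leq2^{1+n/2}.
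\]
With $\kappa:=|B_{\delta_0}|$ and the convention $0/0=0$, define
\begin{equation}\label{e.a.example}
\a:=\mathrm I_3+\kappa\sum_Q2^n\,\frac{J_Q\otimes J_Q}{J_Q\cdot\nabla h},
\end{equation}
and extend $\a$ with period one in $x_3$. This field is symmetric, locally bounded, stationary and ergodic, and $\a\geq\mathrm I_3$. The construction is symmetric about $\{x_3=\frac12\}$, so the equation is invariant under $x_3\mapsto-x_3$. There are $2^{-n}$ edges of level $n$ per unit area, and hence
\[
\langle|\a|\rangle\leq1+\kappa\sum_{n\geq0}\frac{2^{1+n/2}}{m_n}=1+2\kappa\sum_{n\geq0}\frac1{(n+1)^2}<\infty .
\]
Thus~\ref{a.mom} holds.

By~\eqref{e.a.example}, $\a\nabla W=\nabla W+\kappa\sum_Q2^nJ_Q$. Each rectangle of positive level has two halves, so the divergence of this locally finite sum telescopes:
\begin{equation}\label{e.W.super}
\nabla\cdot\a\nabla W=\Delta W+\kappa\sum_{Q\in\mathcal Q_0}\rho_Q\leq0 .
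\end{equation}
The inequality follows from~\eqref{e.h} and the choice of $\kappa$.

\subsection{The solutions}
We now pass from the supersolution $W$ to entire solutions.

\begin{proof}[Proof of Theorem~\ref{t.sharp}]
\emph{Step 1: A supersolution in the half-space.} For integers $j\geq0$ and $0\leq x_3\leq1$, set
\[
\overline W(x+je_3):=3(1-3^{-j})+3^{-j}W(x).
\]
By the choice of $q$, the values and the slopes match across the planes $\{x_3=j\}$. So by~\eqref{e.W.super}, $\nu:=-\nabla\cdot\a\nabla\overline W$ is a nonnegative measure on $\{x_3>0\}$.

Let $\Sigma:=[0,1)^2\times(0,\infty)$. The expected mass of $-\Delta W$ per unit area of the slab is $q'(0)-q'(1)=2$. To see this, test with $\zeta(x')\zeta_3(x_3)$, where the $\Z^2$-translates of $\zeta\in C_c^\infty(\R^2)$ sum to one, and $\zeta_3\in C_c^\infty(0,1)$ equals one near $[\frac14,\frac34]$. The term containing $\Delta\zeta$ has mean zero, because $W$ is stationary and integrable. The measure $\sum_{Q\in\mathcal Q_0}\rho_Q$ has mass one per unit area. Therefore
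\begin{equation}\label{e.deficit}
\E[\nu(\Sigma)]=(2-\kappa)\sum_{j\geq0}3^{-j}=3-\tfrac32\kappa .
\end{equation}
This is less than the flux of $\overline W$ through $\{x_3=0\}$, which is $3$ per unit area. The difference is the current which comes from infinity.

\smallskip
\emph{Step 2: A positive solution in the half-space.} Let $G$ be the Green function of the half-space. It is the increasing limit of the Dirichlet Green functions $G_U$ of bounded smooth subdomains $U$. These exist and are symmetric~\cite{LSW63}, since $\a$ is symmetric and uniformly elliptic on $U$. The function $\overline W-G_U\nu$ is the solution in $U$ with boundary values $\overline W\geq0$. By Harnack's theorem, the decreasing limit
\[
u:=\overline W-G\nu
\]
is a solution in the half-space, and $0\leq u\leq\overline W$. It is stationary under $\Z^2$.

We show that $u\neq0$. Let $g=g(x_3)\geq0$ be smooth and supported in $(0,\frac14)$, with $\int tg(t)\,dt=1$. The function $\hat g(x):=\int\min\{x_3,t\}g(t)\,dt$ takes values in $[0,1]$. It satisfies $-\nabla\cdot\a\nabla\hat g=g$, because $\a=\mathrm I_3$ wherever $\nabla\hat g\neq0$. By the maximum principle, $Gg\leq1$. Using stationarity, the symmetry of $G$ and~\eqref{e.deficit},
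\[
\E\int_\Sigma g\,G\nu=\E\int_\Sigma Gg\,d\nu\leq3-\tfrac32\kappa<3=\E\int_\Sigma g\,\overline W .
\]
So $u\neq0$ with positive probability, and then almost surely by ergodicity. By Harnack's inequality, $u>0$ in the half-space.

For $0<x_3<\frac14$, the function $u$ is harmonic and $0\leq u\leq3x_3$. Its odd extension in $x_3$, still denoted by $u$, is therefore a solution in $\R^3$.

\smallskip
\emph{Step 3: Growth.} Since $|u(x+je_3)|\leq3+W(x)\leq3+S(x)$ for $j\geq0$ and $0\leq x_3\leq1$, the second bound in~\eqref{e.sharp} holds. For the first, recall that $W\leq3$ outside $\mathcal N$, and that $W\leq2h_{n+1}$ on $e_Q+B_{r_n}$.

The edges of level $n$ lie within distance one of a family of parallel lines, whose spacing is at least $c2^{n/2}$ and whose offset is uniformly distributed. So the probability that one of them comes within distance $2^{n/2}n^{-2}+1$ of the $x_3$-axis is $O(n^{-2})$. By the Borel--Cantelli lemma, almost surely for all large $n$, every $x\in e_Q+B_{r_n}$ satisfies $|x'|\geq2^{n/2}n^{-2}$. For such $x$ we have $n\leq C\log|x'|$, and
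\[
h_{n+1}\leq Cn^22^n\leq C|x'|^2\log^6|x'| .
\]
This proves the first bound in~\eqref{e.sharp}.

\smallskip
\emph{Step 4: Linear independence.} By periodicity, the translates $u(\cdot+ke_3)$, $k\in\Z$, are also solutions satisfying~\eqref{e.sharp}. The sequence $a_j:=u(je_3)$ satisfies $|a_j|\leq3$, and it is positive for $j>0$ and negative for $j<0$. Suppose that the translates were linearly dependent. Then $(a_j)_{j\in\Z}$ would be a bounded solution of a nontrivial linear recurrence with constant coefficients. It would thus be a finite combination of sequences $\xi^j$ with $|\xi|=1$, and hence almost periodic. It would then take values close to $a_1>0$ at some negative integers, which is a contradiction.
\end{proof}

\appendix

\section{Construction of the correctors}\label{app}

\begin{proof}[Proof of Proposition~\ref{p.correctors}]
Let $\mathcal H$ be the space of stationary curl-free vector fields $X$ with $\langle X\rangle=0$ and $\langle|X|_\s^2\rangle<\infty$. It is a Hilbert space, because $\langle|X|\rangle^2\leq\Lambda\langle|X|_\s^2\rangle$. Let
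\[
\a_m:=\s+\k\,\indc_{\{|\s^{-1/2}\k\s^{-1/2}|\leq m\}} .
\]
The Lax--Milgram lemma gives $X_m\in\mathcal H$ with $\langle Y\cdot\a_m(e_i+X_m)\rangle=0$ for all $Y\in\mathcal H$. Taking $Y=X_m$ and using~\eqref{e.CS},
\[
\langle|e_i+X_m|_\s^2\rangle=\langle e_i\cdot\a_m(e_i+X_m)\rangle\leq\Lambda^{1/2}\langle|e_i+X_m|_\s^2\rangle^{1/2}.
\]
Let $X$ be a weak limit point of $X_m$, and define $\Phi_i$ by $\nabla\Phi_i=e_i+X$. Then $\langle|\nabla\Phi_i|_\s^2\rangle\leq\Lambda$. If $Y\in\mathcal H$ and $\langle|Y|_\b^2\rangle<\infty$, then $\s^{-1/2}\a_m^tY\to\s^{-1/2}\a^tY$ in mean square. Hence $\langle Y\cdot\a\nabla\Phi_i\rangle=0$ for such $Y$.

Fix a ball $U$. Let $\varphi_0\in H^1_{\s,0}(U)$ be the Riesz representative of the functional $v\mapsto\int\nabla v\cdot\a\nabla\Phi_i$. By~\eqref{e.Omega} we may define $\varphi:=\varphi_0/(1+(\int|\nabla\varphi_0|_\b^2)^{1/2})$. The field $Y(x,\a):=\sum_{z\in\Z^d}\nabla\varphi(x-z,T_z\a)$ belongs to $\mathcal H$ and satisfies $\langle|Y|_\b^2\rangle<\infty$. Therefore
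\[
0=\langle Y\cdot\a\nabla\Phi_i\rangle=\E\int\nabla\varphi\cdot\a\nabla\Phi_i=\E\int\nabla\varphi\cdot\s\nabla\varphi_0 .
\]
This forces $\varphi_0=0$ almost surely, so $\Phi_i$ is a solution.

Finally, $\nabla\phi_i(R\,\cdot)\rightharpoonup0$ in $L^1_\loc$ by~\eqref{e.ergodic}. Let $c_R$ be the average of $\phi_i$ over $B_R$. By Rellich's theorem, $R^{-1}(\phi_i(R\,\cdot)-c_R)\to0$ in $L^1_\loc$. In particular $c_{2R}-c_R=o(R)$, and summing over dyadic scales gives $c_R=o(R)$.
\end{proof}

\small
\begin{thebibliography}{AADKM26}

\bibitem[AF84]{AF84} E. Acerbi and N. Fusco. Semicontinuity problems in the calculus of variations. \emph{Arch. Rational Mech. Anal.} 86 (1984).

\bibitem[AADKM26]{AADKM26} S. Armstrong, B. Avelin, C. De Filippis, T. Kuusi and G. Mingione. Coarse-grained ellipticity and De Giorgi--Nash--Moser theory. arXiv:2601.05690.

\bibitem[AAKT26]{AAKT26} S. Armstrong, B. Avelin, T. Kuusi and A. Turpeinen. Coarse ellipticity and De Giorgi--Nash--Moser theory in the optimal range. arXiv:2610.11879.

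\bibitem[AK25]{AK25} S. Armstrong and T. Kuusi. Renormalization group and elliptic homogenization in high contrast. \emph{Invent. Math.} (2025). arXiv:2405.10732.

\bibitem[AKM19]{AKM19} S. Armstrong, T. Kuusi and J.-C. Mourrat. \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity}. Springer, 2019.

\bibitem[AS16]{AS16} S. Armstrong and C. Smart. Quantitative stochastic homogenization of convex integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).

\bibitem[AL87]{AL87} M. Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40 (1987).

\bibitem[AL89]{AL89} M. Avellaneda and F.-H. Lin. Un th\'eor\`eme de Liouville pour des \'equations elliptiques \`a coefficients p\'eriodiques. \emph{C. R. Acad. Sci. Paris S\'er. I} 309 (1989).

\bibitem[BFO18]{BFO18} P. Bella, B. Fehrman and F. Otto. A Liouville theorem for elliptic systems with degenerate ergodic coefficients. \emph{Ann. Appl. Probab.} 28 (2018).

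\bibitem[BS21]{BS21} P. Bella and M. Sch\"affner. Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations. \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem[BB98]{BB98} M. Bellieud and G. Bouchitt\'e. Homogenization of elliptic problems in a fiber reinforced structure. Nonlocal effects. \emph{Ann. Scuola Norm. Sup. Pisa} 26 (1998).

\bibitem[BDKY15]{BDKY15} I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin. Disorder, entropy and harmonic functions. \emph{Ann. Probab.} 43 (2015).

\bibitem[CSW05]{CSW05} L. Caffarelli, P. Souganidis and L. Wang. Homogenization of fully nonlinear, uniformly elliptic and parabolic partial differential equations in stationary ergodic media. \emph{Comm. Pure Appl. Math.} 58 (2005).

\bibitem[CS02]{CS02} M. Camar-Eddine and P. Seppecher. Closure of the set of diffusion functionals with respect to the Mosco-convergence. \emph{Math. Models Methods Appl. Sci.} 12 (2002).

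\bibitem[CO60]{CO60} R. Chacon and D. Ornstein. A general ergodic theorem. \emph{Illinois J. Math.} 4 (1960).

\bibitem[CM97]{CM97} T. Colding and W. Minicozzi. Harmonic functions on manifolds. \emph{Ann. of Math.} 146 (1997).

\bibitem[Feh23]{Feh23} B. Fehrman. Large-scale regularity in stochastic homogenization with divergence-free drift. \emph{Ann. Appl. Probab.} 33 (2023).

\bibitem[FO16]{FO16} J. Fischer and F. Otto. A higher-order large-scale regularity theory for random elliptic operators. \emph{Comm. Partial Differential Equations} 41 (2016).

\bibitem[GNO20]{GNO20} A. Gloria, S. Neukamm and F. Otto. A regularity theory for random elliptic operators. \emph{Milan J. Math.} 88 (2020).

\bibitem[JKO94]{JKO94} V. Jikov, S. Kozlov and O. Oleinik. \emph{Homogenization of Differential Operators and Integral Functionals}. Springer, 1994.

\bibitem[KS80]{KS80} D. Kinderlehrer and G. Stampacchia. \emph{An Introduction to Variational Inequalities and Their Applications}. Academic Press, 1980.

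\bibitem[Koz85]{Koz85} S. Kozlov. The method of averaging and walks in inhomogeneous environments. \emph{Russian Math. Surveys} 40 (1985).

\bibitem[Lau25]{Lau25} A. Lau. Stochastic homogenization of coarse-grained elliptic equations. arXiv:2512.18469.

\bibitem[LMPU16]{LMPU16} L. Levine, M. Murugan, Y. Peres and B. Ugurcan. The divisible sandpile at critical density. \emph{Ann. Henri Poincar\'e} 17 (2016).

\bibitem[LSW63]{LSW63} W. Littman, G. Stampacchia and H. Weinberger. Regular points for elliptic equations with discontinuous coefficients. \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963).

\end{thebibliography}

\end{document}
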